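\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\q}{\mathbf q}
\newcommand{\m}{\mathbf m}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{d^{\dagger}}

\title{Stable carpets determine their duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Boltzmann planar maps with large faces, of index $\alpha\in[3/2,2)$, whose scaling limit is the stable carpet. We show that the dual graph distances between large faces converge jointly with the map, and that their limit is a deterministic function of the carpet. It is obtained by counting the jumps of length at most $\eps$ needed to travel from face to face, renormalizing, and letting $\eps\to0$. The critical Cauchy case $\alpha=3/2$ is included. The proof interpolates between two distances by means of the peeling process. Its only geometric input is that faces of the carpet do not touch.
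\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

A planar map carries two graph distances: the \emph{primal} distance $d$ between vertices, and the \emph{dual} distance $\dd$ between faces, two faces being adjacent when they share an edge. Each determines the map's geometry in its own way. This paper asks whether one can be recovered from the other in the scaling limit.

\subsubsection*{Maps with small faces}
For uniform triangulations, Curien \& Le Gall \cite{CLG19} proved that the two distances are asymptotically proportional, so that a map and its dual converge to the same Brownian sphere. Leh\'ericy \cite{Leh22} obtained related results for quadrangulations and general maps.

\subsubsection*{Stable maps}
Le Gall \& Miermont \cite{LGM11} introduced maps whose face degrees are in the domain of attraction of a stable law of index $\alpha\in(1,2)$. At $\alpha=3/2$, Kortchemski \& Richier \cite{KR19} used condensation in Cauchy trees to support the prediction that large faces are self-avoiding. Curien, Miermont \& Riera \cite{CMR25} then proved that stable maps converge for the primal distance. When $\alpha\ge3/2$ the limit is the \emph{stable carpet}, a Sierpi\'nski carpet whose faces are bounded by disjoint simple loops.

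\subsubsection*{Dual stable maps}
In the dual, large faces become hubs and the geometry changes completely. Dual distances from the root were studied in \cite{BC17,BBCK18} for $\alpha>3/2$, and in \cite{BCM18,Kam23a,Kam23b} for $\alpha=3/2$. Kammerer \cite{Kam23b,Kam24} conjectured that the whole matrix of dual distances between large faces converges. For $\alpha=3/2$ the limit should be the metric on the loops of a $\mathrm{CLE}_4$ built in \cite{KKMT26}, which is described there informally as the dual of the $3/2$-stable carpet.

The primal theory rests on labelled trees and the dual theory on peeling. The two distances have different orders of magnitude, and to our knowledge no relation between their limits was known. We prove that the stable carpet determines the dual limit, through an explicit formula.

\subsection{Chains of faces}

Consider a map with its primal distance, or a stable carpet. The distance between two faces is the smallest distance between points of their boundaries. For $\rho\ge0$, set
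\[
N_\rho(f,f')=\min\big\{r:\ \text{there are faces } f=g_0,\dots,g_r=f' \text{ with } d(g_{i-1},g_i)\le\rho \text{ for all } i\big\}.
\]
Thus $N_\rho$ counts jumps of length at most $\rho$ when crossing a face is free. It only involves the primal distance.

\subsection{Framework and scaling constants}

Given nonnegative weights $\q=(q_k)_{k\ge1}$, a rooted bipartite planar map $\m$ has weight $w(\m)=\prod_f q_{\deg(f)/2}$. Let $W^{(p)}$ be the total weight of maps with a root face of degree $2p$, when that face is given weight $1$. Throughout, we assume that for some $c,\gamma>0$,
\begin{equation}\label{H}\tag{$\mathrm H_\q$}
W^{(p)}\ \underset{p\to\infty}{\sim}\ \frac\gamma2\,c^{p+1}p^{-a},\qquad a=\alpha+\frac12,\qquad \alpha\in[3/2,2).
\end{equation}
This is the non-genericity assumption of \cite{CMR25}, see \cite[Chapter 5]{Cur23}.

Let $\M_n$ be a map sampled proportionally to $w$ among maps with at least $n$ vertices, and let $f_1,f_2,\dots$ be its faces by decreasing degree. By \cite{CMR25}, there is $s_\q>0$ such that, with $\ell=\lfloor(s_\q n)^{1/\alpha}\rfloor$, the space $\ell^{-1/2}\cdot\M_n$ converges in distribution to
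\[
\cS=J^{1/(2\alpha)}\cdot\cS_\alpha,\qquad \P(J\ge x)=x^{-1-1/\alpha}\quad(x\ge1).
\]
Here $\cS_\alpha$ is the stable carpet of unit volume and $J$ is independent of it. The largest degrees are of order $\ell$. We write $F_1,F_2,\dots\subset\cS$ for the face boundaries by decreasing perimeter. The scale of dual distances is
\[
\sigma_n=n^{1-3/(2\alpha)}\quad\text{if }\alpha>3/2,\qquad \sigma_n=\ln n\quad\text{if }\alpha=3/2.
\]

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\alpha\in[3/2,2)$. There is a deterministic function $\theta$, which tends to $0$ at $0$ and is regularly varying there with index $2\alpha-3$, such that the following holds.
\begin{enumerate}
\item For all $i,j$, the limit
\[
D^\dagger(F_i,F_j)=\lim_{\eps\to0}\ \theta(\eps)\,N_\eps(F_i,F_j)
\]
exists in probability. Almost surely, $D^\dagger$ is a distance on the faces of $\cS$.
\item For every $\q$ satisfying \eqref{H} there is $C_\q>0$ such that
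\[
\left(\frac{1}{\sqrt\ell}\cdot\M_n,\ (f_i)_{i\ge1},\ \Big(\frac{\dd(f_i,f_j)}{C_\q\,\sigma_n}\Big)_{i,j\ge1}\right)
\ \xrightarrow[n\to\infty]{(d)}\
\Big(\cS,\ (F_i)_{i\ge1},\ \big(D^\dagger(F_i,F_j)\big)_{i,j\ge1}\Big).
\]
\end{enumerate}
\end{theorem}

In (2), the first two entries converge in the Gromov--Hausdorff sense for spaces with marked closed sets, and the matrix converges in the product topology. Existence of a limit for the dual matrix is a by-product. The point of the theorem is that this limit contains no randomness beyond the carpet, although dual adjacency is a microscopic property of the map.

The function $\theta(\eps)$ is the limiting probability that two typical large faces are within distance $\eps$ of each other. It is slowly varying exactly when $\alpha=3/2$. This gives a precise form to the picture in \cite[Section 6]{KR19} of critical faces that avoid each other only narrowly.

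Theorem~\ref{thm:main} follows from a discrete statement, valid at every intermediate scale.

\begin{theorem}\label{thm:discrete}
Assume \eqref{H} and let $0\le\rho_n=o(n^{1/(2\alpha)})$. There are constants $K_n>0$ such that for all $i\ne j$,
\[
\frac{\dd(f_i,f_j)}{K_n\,N_{\rho_n}(f_i,f_j)}\ \xrightarrow[n\to\infty]{(\P)}\ 1.
\]
\end{theorem}

The proof has three steps. First, exploring from one large face towards another defines a clock whose law does not depend on the exploration. We show that any chain distance with small steps is proportional to the clock of its own exploration, the key being that the two faces can be exchanged. So $\dd$ and $N_\rho$ have the same law up to a constant.

Next, we allow both kinds of steps and vary their relative price. The derivative of the distance in this price is the share of a geodesic spent on one kind of step. Using equality in law from \emph{every} starting perimeter, we show that this share is deterministic. Finally, at extreme prices the mixed distance is close to $\dd$ or to $N_\rho$.

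Several ingredients are borrowed. The peeling process is Budd's \cite{Bud16}. Uniform positions along backward geodesics are used by Kammerer \cite{Kam24}. Concavity of passage times in the weights goes back to \cite{HW65}. Turning an inequality into an equality by comparing laws is familiar from \cite{LG13}.

\begin{remark}
We do not treat the dense phase $\alpha<3/2$, where faces touch, nor the conditioning on exactly $n$ vertices. We do not identify $D^\dagger$ with the $\mathrm{CLE}_4$ metric. At $\alpha=3/2$ the dual maps have no Gromov--Hausdorff limit \cite{Kam23a}, which is why we use the product topology.
\end{remark}

\section{Maps with two marked faces}

From now on $\ell\to\infty$. The \emph{$K$-window} is the interval $[\ell/K,K\ell]$. A statement holds \emph{uniformly} if, for each fixed $K$, it holds uniformly over $p,k$ in the $K$-window. The letter $C$ denotes positive constants that may change from line to line.

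\subsection{Enumeration}

For $j\ge0$ set $\nu(j)=q_{j+1}c^j$ and $\nu(-j-1)=2W^{(j)}c^{-j-1}$, with $W^{(0)}=1$. By \cite[Chapters 5 and 10]{Cur23}, $\nu$ is a probability measure on $\mathbb Z$ with
\begin{equation}\label{tails}
\nu(-j)\sim\gamma j^{-a},\qquad \nu([j,\infty))\sim Cj^{1-a},
\end{equation}
and the $\nu$-random walk $S$ is such that $n^{-1/(a-1)}S_n$ converges to a stable law, without centering. In particular, a step truncated at level $x$ has mean $O(x^{2-a})$ and second moment $O(x^{3-a})$. Wald's identities and Doob's inequality then give, for every stopping time $T$ and $x\ge1$,
\begin{equation}\label{max}
\P\Big(\max_{n\le T}|S_n|>x\Big)\le Cx^{1-a}\,\E[T].
\end{equation}

Consider bipartite maps with two distinct rooted faces of weight $1$: the \emph{root face}, of degree $2p$, and the \emph{target}, of degree $2k$. Let $W^{(p,k)}$ be their total weight and $\P^{(p,k)}$ the associated law. By \cite{CF12},
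\begin{equation}\label{h}
h(p,k):=c^{-p-k}W^{(p,k)}=\frac{pk}{p+k}\binom{2p}{p}\binom{2k}{k}4^{-p-k}\asymp\frac{\sqrt{pk}}{p+k}.
\end{equation}
Put $h(p,k)=0$ for $p\le0$. The law $\P^{(p,k)}$ is invariant under moving the root around the root face, and exchanging the two faces turns it into $\P^{(k,p)}$.

The formula of \cite{CF12} is an identity of formal series. It says that $W^{(p,k)}$ is proportional to $R^{p+k}$, where $R=x+\sum_j\binom{2j-1}{j}q_jR^j$ and $x$ marks vertices. Hence the vertices and unmarked faces under $\P^{(p,k)}$ are counted by the leaves and internal nodes of $p+k$ independent Bienaym\'e--Galton--Watson trees, a face of degree $2j$ corresponding to a node with $j$ children. The offspring law is critical and in the domain of attraction of an $\alpha$-stable law \cite{LGM11,JS15}. Therefore, uniformly,
\begin{equation}\label{tight}
\ell^\alpha/\#\{\text{vertices}\}\quad\text{and}\quad\#\{f:\deg f\ge\eps\ell\}\quad\text{are tight under }\P^{(p,k)},
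\end{equation}
for every $\eps>0$.

\subsection{Peeling and the clock}

We use the peeling exploration of \cite{Bud16,Cur23}, started from the root face. A step reveals what lies behind a boundary edge of the unexplored hole. This is a new unmarked face, another boundary edge, or the target. In the second case the hole splits, and we reveal the part that does not contain the target. In the third case the target is \emph{found} and we stop.

Let $2P_n$ be the perimeter of the hole after $n$ steps. Given the past, the map $\m_H$ filling the hole $H$ has law $\P^{(P_n,k)}$. Whatever the choice of peeled edges, $(P_n)$ is a Markov chain which, from $x$,
\begin{equation}\label{chain}
\text{jumps to }x+j\text{ with probability }\frac{\nu(j)\,h(x+j,k)}{h(x,k)},\quad
\text{and is killed with probability }\frac{k\,\nu(-x-k)}{h(x,k)}.
\end{equation}
Killing means that the target is found.

Let $\Q_p$ be the law of the exploration whose perimeter steps are i.i.d.\ with law $\nu$, stopped when $P_n\le0$. Under $\Q_p$, gluings go left or right with probability $1/2$ and cut-off holes are filled with Boltzmann maps. This law does not involve $k$. On the event that the target has not been found by a stopping time $T$, the density of $\P^{(p,k)}$ with respect to $\Q_p$ is $h(P_T,k)/h(p,k)$.

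A step made at half-perimeter $x$ is given \emph{duration} $\ell^{2-a}/x$. The \emph{clock} $\tau$ is the total duration of the steps until the target is found. Its value depends on the exploration, but by \eqref{chain} its law does not.

\begin{lemma}\label{lem:clock}
Uniformly, the probability under $\P^{(p,k)}$ that $(P_n)$ leaves the $K'$-window tends to $0$ as $K'\to\infty$. Moreover, $\tau$ and $1/\tau$ are tight.
\end{lemma}

\begin{proof}
By \eqref{chain}, $1/h(P_n,k)$, set to $0$ after killing, is a supermartingale. The first claim follows from the maximal inequality and \eqref{h}. Inside a window, both the killing probability and the duration of a step are of order $\ell^{1-a}$. This gives the second claim.
\end{proof}

\subsection{Chains and rounds}

Fix $\rho\ge0$. A \emph{dual move} joins two faces sharing an edge, called its witness. A \emph{primal move} joins two faces linked by a path of at most $\rho$ edges, again called its witness. Give these moves costs $b,b'\in(0,\infty]$, not both infinite, and let $s$ be the largest finite cost. Let $\delta(\m)$ be the least cost of a chain of moves from the root face to the target. The costs $(1,\infty)$ give $\dd$, and the costs $(\infty,1)$ give $N_\rho$.

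Let $H$ be the hole at some stage of an exploration. For a boundary edge $y$ of $H$, let $G(y)$ be the explored face incident to $y$. A dual move \emph{meets} $H$ if its witness is an edge of $\m_H$. A primal move meets $H$ if its witness contains a vertex of $\m_H$. We use two observations.
\begin{enumerate}
\item[(A)] A chain from the root face to the target has a last move whose witness touches the boundary of $H$. From that move on, it yields a chain of $\m_H$ issued from its root face. In particular $\delta(\m_H)\le\delta(\m)$.
\item[(B)] A chain of $\m_H$ issued from its root face \emph{starts at} a boundary edge $y$, meaning that its first witness is $y$ or leaves from the origin of $y$. It yields a chain of $\m$ issued from $G(y)$, with the same moves.
\end{enumerate}

Let $M\ge s$. Call a boundary edge $y$ \emph{due} if some chain of total cost at most $M$, issued from the root face, stays in the explored part until its last move, and this move either crosses $y$ or is a primal move reaching an endpoint of $y$ through the explored part. A \emph{round of radius $M$} peels due edges, in any order, until none is left or the target is found. The next round is then performed in $\m_H$.

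\begin{lemma}\label{lem:round}
A round finds the target if and only if $\delta(\m)\le M$. If it ends with a hole $H$, then no chain of cost at most $M$ issued from the root face meets $H$, and each $G(y)$ is reached by an explored chain of cost at most $M$. If the target is found in round number $r$, then
\[
(r-1)(M-s)\le\delta(\m)\le rM.
\]
For $\dd$ or $N_\rho$ and $M=1$, we have $\delta(\m)=r$.
\end{lemma}

\begin{proof}
A face revealed behind a due edge is reached by an explored chain of cost at most $M$. Conversely, if a chain of cost at most $M$ meets the hole, its first move to do so makes an edge due. This proves the first two claims.

By (B), $\delta(\m)\le M+\delta(\m_H)$. The part of any chain before its first move meeting $H$ costs more than $M-s$. So (A) gives $\delta(\m)\ge M-s+\delta(\m_H)$. For unit costs and $M=1$, that part costs at least $1$. It remains to iterate.
\end{proof}

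Rounds of radius $1$ for $\dd$ and for $N_\rho$ are called \emph{dual layers} and \emph{primal layers}.

\section{Estimates for rounds}

The parameters $\rho,b,b',M$ may now depend on $\ell$. Set $\pi(p,k)=\P^{(p,k)}(\delta\le M)$. The round is \emph{negligible} if $\pi(p,k)\to0$ uniformly.

\subsection{Large faces do not touch}

We first record what we use from the literature. Let $V_n$ and $E_n$ be the numbers of vertices and edges of $\M_n$.

\begin{proposition}[\cite{CMR25,LGM11,Kor12}]\label{prop:input}
The weight of maps with at least $n$ vertices is equivalent to $Cn^{-1-1/\alpha}$. The maps $\M_n$ can be coupled so that, almost surely:
\begin{enumerate}
\item $V_n/n\to J$, $E_n/V_n$ tends to a constant, and $\deg(f_i)/\ell\to J^{1/\alpha}\Delta_i$. Here $(\Delta_i)$ decreases strictly to $0$, and $J$ is independent of $(\Delta_i)$ and $\cS_\alpha$.
\item In a common metric space, $\ell^{-1/2}\cdot\M_n\to\cS$ and the vertex set of $f_i$ converges to $F_i$, for the Hausdorff distance. If $i_n\to\infty$, then $f_{i_n}$ has diameter $o(\sqrt\ell)$.
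\item $\cS$ is compact and connected. The $F_i$ are pairwise disjoint and their union is dense.
\end{enumerate}
\end{proposition}

The first claim and (1) are properties of the coding tree conditioned on its number of leaves. Item (3) is part of the description of the topology in \cite{CMR25}.

Item (2) is \cite[Theorem 1.1]{CMR25} in the form in which it is proved there. Namely, the coding path converges to a stable excursion $X$, and the distances between vertices, listed in the order of the tree, converge uniformly to a continuous pseudo-distance $D^*$ on $[0,1]$. This pseudo-distance vanishes on pairs of times identified in the looptree of $X$. A face corresponds to a jump of the coding path, and its vertices to the first passages through the levels of that jump. So the vertices of $f_i$ converge to the image $F_i$ of the $i$-th loop. The vertices of a face with a vanishing jump converge to times identified in the looptree, which gives the statement on diameters.

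To pass between $\M_n$ and $\P^{(p,k)}$, let $\Phi$ be a nonnegative function of an unrooted map with two distinct marked faces. Counting rootings gives
\begin{equation}\label{reroot}
\sum_\m\frac{w(\m)}{2\,\#\mathrm{Edges}(\m)}\sum_{f\ne f'}\Phi(\m,f,f')
=\frac{c^2}{4}\sum_{p,k}\frac{\nu(p-1)\nu(k-1)h(p,k)}{pk}\,\E^{(p,k)}[\Phi].
\end{equation}
By \eqref{tails} and \eqref{h}, the coefficients on the right with $p,k$ in the $K$-window have a sum equivalent to $C_K\ell^{-2\alpha-1}$. Let $\Pi_{\ell,K}$ be the corresponding normalized mixture of the laws $\P^{(p,k)}$. Since $\ell^{-2\alpha-1}\asymp n^{-2-1/\alpha}$, we get for any event $B$
\begin{equation}\label{transfer}
\P\left(\begin{array}{c}E_n\le Ln,\text{ and two faces of }\M_n\text{ with}\\ \text{half-degrees in the $K$-window satisfy }B\end{array}\right)\le C_{K,L}\max_{p,k}\P^{(p,k)}(B),
\end{equation}
the maximum being over the $K$-window.

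Below, $d$ also denotes the primal distance between the two marked faces.

\begin{lemma}\label{lem:theta}
For $K>1$ and $\eps>0$, the limit $\theta_K(\eps)=\lim_\ell\Pi_{\ell,K}(d\le\eps\sqrt\ell)$ exists. It tends to $0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal G_L$ be the event that there are at least $\ell^\alpha/L$ vertices and at most $L$ faces of degree at least $2\ell/K$. By \eqref{tight}, its complement has uniformly small probability when $L$ is large.

By \eqref{reroot}, $\Pi_{\ell,K}(d\le\eps\sqrt\ell,\ \mathcal G_L)$ is a convergent constant times the expectation of a bounded functional of $\M_{\lceil\ell^\alpha/L\rceil}$. On $\mathcal G_L$, this functional is $\ell^\alpha/\#\mathrm{Edges}$ times the number of pairs of faces in the window at distance at most $\eps\sqrt\ell$. It converges by Proposition~\ref{prop:input}, since $J$ has a density and so no limiting degree or distance falls on a threshold. The limit vanishes as $\eps\to0$ because the $F_i$ are disjoint. Now let $L\to\infty$.
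\end{proof}

\begin{proposition}\label{prop:notouch}
If $\rho=o(\sqrt\ell)$, primal layers are negligible. So are dual layers.
\end{proposition}

\begin{proof}
Here $\pi(p,k)=\P^{(p,k)}(d\le\rho)$. We claim that $\pi(p,k)-\pi(p',k)\to0$ when $p,p',k$ stay in a window and $p/p'\to1$.

Choose $m\to\infty$ with $|p-p'|\ll m^{1/(a-1)}\ll\ell$. Fix an edge of the root face, and peel $m$ times the boundary edge opposite to it. By \eqref{max} and the density formula, with high probability the target is not found and $P$ varies by $o(\ell)$. All but $o(\ell)$ edges of the final hole $H$ then belong to the root face.

In $\m_H$, pick uniformly a corner of the root face from which a shortest path to the target starts. By rotation invariance, this corner is uniform and independent of the length of the path. With high probability it is thus a corner of the original root face, and then $d$ is the same in $\m$ and in $\m_H$. Hence
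\[
\pi(p,k)=\E[\pi(p+S_m,k)]+o(1),
\]
and likewise for $p'$. By the local limit theorem \cite[Theorem 4.2.1]{IL71}, the total variation distance between $p+S_m$ and $p'+S_m$ tends to $0$. This proves the claim. By symmetry, it also holds in the variable $k$.

Now let $(p,k)$ stay in the $K$-window. For fixed $\eta\in(0,1)$, the box $[p,(1+\eta)p]\times[k,(1+\eta)k]$ has $\Pi_{\ell,2K}$-mass bounded below, by \eqref{tails}. By Lemma~\ref{lem:theta} and a diagonal argument, there are $p'\sim p$ and $k'\sim k$ with $\pi(p',k')\to0$. Thus $\pi(p,k)\to0$. The statement for dual layers follows, since faces sharing an edge are at primal distance $0$.
\end{proof}

\subsection{The mean duration of a round}

Let $N$ be the number of steps in a round started at half-perimeter $p$. For $\eta\in(0,1/2)$, let $T$ be the first $n$ such that $|P_n/p-1|>\eta$ or $n\ge\eta\ell^{a-1}$. Set $\bar N(p)=\Q_p[N\wedge T]$. By \eqref{max} and Markov's inequality, for $p$ in the $K$-window,
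\begin{equation}\label{exit}
\Q_p(T<N)\le C_{\eta,K}\,\ell^{1-a}\bar N(p).
\end{equation}
We define the \emph{mean duration} of the round as
\[
t=\frac{2^a}{\gamma}\,h(\ell,\ell)\,\pi(\ell,\ell)>0.
\]
The next result explains the name. Its content is that $t$ does not depend on the perimeter.

\begin{proposition}\label{prop:duration}
For a negligible round, $t\to0$ and, uniformly,
\begin{equation}\label{hom}
\frac{\ell^{2-a}\bar N(p)}{p}=\big(1+O(\eta)+o(1)\big)\,t,\qquad
h(p,k)\pi(p,k)\sim\gamma\,\ell^{a-2}\frac{pk}{(p+k)^a}\,t.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:round} and \eqref{chain},
\[
h(p,k)\pi(p,k)=\Q_p\Big[\sum_{n<N}k\,\nu(-P_n-k)\Big].
\]
The terms with $n<T$ contribute $(1+O(\eta)+o(1))\,\gamma k(p+k)^{-a}\bar N(p)$, which is of order $\ell^{1-a}\bar N(p)$.

If the round finds the target after time $T$, then by (A) the map filling the hole at time $T$ satisfies $\delta\le M$. The other terms therefore contribute at most
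\[
\Q_p(T<N)\,\sup_xh(x,k)\pi(x,k).
\]
The supremum tends to $0$, because $\pi$ vanishes on every window and $h$ is small outside a large one. By \eqref{exit}, these terms are $o(\ell^{1-a}\bar N(p))$. We obtain
\[
\Lambda(p,k):=\frac{h(p,k)\pi(p,k)(p+k)^a}{\gamma\,pk}=\big(1+O(\eta)+o(1)\big)\frac{\bar N(p)}{p}.
\]

The right side does not depend on $k$, and $\Lambda$ does not depend on $\eta$. Hence $\Lambda(p,k)\sim\Lambda(p,\ell)$ uniformly. But $\Lambda$ is symmetric, since the two marked faces can be exchanged. So $\Lambda(p,\ell)=\Lambda(\ell,p)\sim\Lambda(\ell,\ell)=\ell^{a-2}t$.
\end{proof}

For dual layers we recover a computation of \cite{BC17,BCM18}.

\begin{lemma}\label{lem:dual}
The mean duration of a dual layer is equivalent to $C\ell^{2-a}$ if $a>2$, and to $C/\ln\ell$ if $a=2$.
\end{lemma}

\begin{proof}
Peel the root edges from left to right under $\Q_\ell$. Put $U_n=2i$ if step $n$ is a gluing to the right that decreases $P$ by $i$, and $U_n=1$ otherwise. These variables are i.i.d. The layer has ended once $U_1+\dots+U_n\ge2\ell$. Gluings to the left remove at most $2\max_n(\ell-P_n)$ further root edges.

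In probability, $U_1+\dots+U_n$ is equivalent to $n\E[U_1]$ if $a>2$, and to $\gamma n\ln n$ if $a=2$. Over the relevant $o(\ell^{a-1})$ steps, $P$ varies by $o(\ell)$. So $N\wedge T$ is equivalent in probability to $2\ell/\E[U_1]$, respectively $2\ell/(\gamma\ln\ell)$. The passage time of $\sum U_n$ above $2\ell$ has geometric tails on the scale of its median, so expectations converge too. Apply \eqref{hom}.
\end{proof}

\subsection{A law of large numbers}

We write $o_\P(1)$ for a quantity tending to $0$ in $\P^{(p,k)}$-probability, uniformly.

\begin{proposition}\label{prop:lln}
Perform successive rounds according to a deterministic schedule, each of one of finitely many negligible types. Let $t_i$ be the mean duration of round $i$, and suppose that the target is found in round $r$. Then the clock of this exploration satisfies
\[
\tau=t_1+\dots+t_r+o_\P(1).
\]
\end{proposition}

\begin{proof}
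Fix $K'$ and $L$. Stop when $P$ leaves the $K'$-window, or after the first round for which $t_1+\dots+t_i>L$. Split the duration of round $i$ as $X_i+X_i'$, where $X_i$ accounts for the steps before its time $T$.

Before time $T$ the density with respect to $\Q$ is $1+O(\eta)+o(1)$. So \eqref{hom} shows that the conditional mean of $X_i$ given the previous rounds is $(1+O(\eta)+o(1))t_i$. Also $X_i\le C_{K'}\eta$. The martingale formed by the centered $X_i$ thus has variance at most $C_{K'}\eta(L+1)$.

By \eqref{exit} and \eqref{hom}, round $i$ continues beyond its time $T$ with conditional probability at most $C_{\eta,K'}t_i$. If it does so from inside the window, then by (A) and negligibility it finds the target with probability $o(1)$. Inside the window, the killing probability of a step is comparable to its duration. Hence the expected remaining duration, up to leaving the window, is also $o(1)$. Summing over $i$, the $X_i'$ contribute $o(1)$ in expectation.

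Let $\ell\to\infty$ and then $\eta\to0$. Up to the stopping time, the elapsed duration and $t_1+\dots+t_i$ differ by $o_\P(1)$, simultaneously for all $i$. By Lemma~\ref{lem:clock}, when $K'$ and $L$ are large the target is found before we stop, with probability close to $1$.
\end{proof}

\section{Comparison of the two distances}

Let $\rho=o(\sqrt\ell)$. Write $t$ and $t'$ for the mean durations of a dual layer and of a primal layer, so that $t\le t'\to0$. By Lemma~\ref{lem:round} and Proposition~\ref{prop:lln}, each of $t\dd$ and $t'N_\rho$ is within $o_\P(1)$ of a clock. The two clocks have the same law, but they come from different explorations. The goal of this section is the following.

\begin{proposition}\label{prop:compare}
We have $t\,\dd-t'N_\rho=o_\P(1)$.
\end{proposition}

\subsection{Mixed distances}

For $\lambda>0$, let $\delta_\lambda$ be the distance with costs $(b,b')=(t,\lambda t')$. We consider its rounds of radius $M=\sqrt{t'}$. Let $\mu_\lambda$ be their mean duration, $r_\lambda$ the round in which the target is found, and $\kappa_\lambda=M/\mu_\lambda$.

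\begin{lemma}\label{lem:mixed}
For fixed $\lambda$ these rounds are negligible. Both $\delta_\lambda/\kappa_\lambda$ and $r_\lambda\mu_\lambda$ are within $o_\P(1)$ of the clock of this exploration. Moreover, for fixed $\lambda\le\lambda'$,
\begin{equation}\label{kappa}
\frac{\lambda}{1+\lambda}-o(1)\le\kappa_\lambda\le\min(1,\lambda)+o(1),\qquad
1-o(1)\le\frac{\kappa_{\lambda'}}{\kappa_\lambda}\le\frac{\lambda'}{\lambda}+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Explore by \emph{blocks}, each made of one primal layer followed by $\lfloor b'/t\rfloor$ dual layers. Let $H_j$ be the hole after $j$ blocks. We claim that no chain of cost less than $jb'$ issued from the root face meets $H_j$.

Assume this for $j$, and take a chain of cost less than $(j+1)b'$. Consider the first move that brings its cost to at least $jb'$. The earlier moves avoid $H_j$. This move avoids the hole left by the next primal layer. The later moves cost less than $b'$ in total, so they are dual moves and there are at most $\lfloor b'/t\rfloor$ of them. Each avoids the hole left by one more dual layer. This proves the claim.

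The mean durations in a block add up to at most $t'+b'=(1+\lambda)t'$. By Proposition~\ref{prop:lln}, the clock $\tilde\tau$ of the block exploration satisfies
\begin{equation}\label{lower}
\delta_\lambda\ge\frac{\lambda}{1+\lambda}\,\tilde\tau-o_\P(1).
\end{equation}
Since $M\to0$ and $1/\tilde\tau$ is tight, the rounds of $\delta_\lambda$ are negligible. Since $s/M\to0$, the second statement follows from Lemma~\ref{lem:round} and Proposition~\ref{prop:lln}.

Finally, we have the pointwise bounds
\[
\delta_\lambda\le t\dd,\qquad \delta_\lambda\le\lambda t'N_\rho,\qquad \delta_\lambda\le\delta_{\lambda'}\le\frac{\lambda'}{\lambda}\,\delta_\lambda.
\]
In these bounds and in \eqref{lower}, each side is asymptotically a constant times a clock. All clocks have the same law, which is tight in $(0,\infty)$. Comparing laws gives \eqref{kappa}.
\end{proof}

\subsection{Interpolation}

Fix $\eta\in(0,1)$ and an integer $I\ge1/\eta$, and put $A=e^{I\eta}$. For $|j|\le I+1$, let $\lambda_j=e^{j\eta}$ and $T_j=\delta_{\lambda_j}/\kappa_{\lambda_j}$. Passing to a subsequence, assume that $\kappa_{\lambda_j}$ converges to some $\kappa_j$. By \eqref{kappa},
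\[
\varphi_j:=\eta^{-1}\ln(\kappa_{j+1}/\kappa_j)\in[0,1].
\]
Put $\beta_j=\varphi_{j-1}-\varphi_j$.

We shall use the following fact. If $U,U'$ take values in $[0,1]$ and $\E[U]-\E[U']\to0$, then
\begin{equation}\label{fact}
\E|U-U'|=2\,\E[(U-U')_+]+o(1).
\end{equation}
It applies to any two of the variables $e^{-T_j}$, $e^{-t\dd}$ and $e^{-t'N_\rho}$, since each has mean $\E^{(p,k)}[e^{-\tau}]+o(1)$.

\begin{lemma}\label{lem:step}
There is a constant $C$, independent of $\eta$, $I$ and $j$, such that for $|j|\le I$ we have $\beta_j\ge-C\eta$ and, uniformly,
\[
\E^{(p,k)}\big|e^{-T_j}-e^{-T_{j+1}}\big|\le C\eta\sqrt{\eta+|\beta_j|}+o(1).
\]
\end{lemma}

\begin{proof}
Explore by the rounds of $\delta_{\lambda_j}$, and drop the index $\lambda_j$ from $r$, $\mu$ and $\kappa$. Before each round, move the root of the current map to a uniform corner of its root face.

\smallskip
\emph{Step 1: a test chain.}
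The last round provides a chain of cost at most $M$ to the target. It starts at a boundary edge $y$ of the preceding hole. By Lemma~\ref{lem:round}, the preceding round provides a chain of cost at most $M$ to $G(y)$, and so on backwards. We make each choice by a fixed rule that depends only on the re-rooted round and on $y$. By (B), these $r$ pieces form a chain from the root face to the target.

Let $\psi_i\in[0,M]$ be the total cost of the primal moves in the piece from round $i$. Put
\[
Y=r\mu,\qquad z_i=\psi_i/\kappa-\varphi_j\mu,\qquad Z=z_1+\dots+z_r.
\]
Then $|z_i|\le\mu$ and $Y=T_j+o_\P(1)$. Pricing the same chain at $\lambda_{j\pm1}$ gives
\[
\delta_{\lambda_{j\pm1}}\le rM+(e^{\pm\eta}-1)\sum_i\psi_i.
\]
We divide by $\kappa_{\lambda_{j\pm1}}$ and expand in $\eta$. For large $\ell$,
\begin{equation}\label{test}
T_{j+1}\le Y+\eta Z+C\eta^2Y,\qquad T_{j-1}\le Y-\eta Z+\eta\beta_jY+C\eta^2Y.
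\end{equation}

\smallskip
\emph{Step 2: the mean of $Z$.}
Let $\Gamma(p)=\E^{(p,k)}[Ze^{-Y}]$, so that $|\Gamma|\le1$. By convexity,
\[
e^{-Y}-e^{-T_{j\pm1}}\le e^{-Y}(T_{j\pm1}-Y).
\]
The left side has mean $o(1)$, by equality of the laws of clocks. So \eqref{test} yields, uniformly,
\begin{equation}\label{mean}
-C\eta-o(1)\le\Gamma(p)\le\beta_j\,\E^{(p,k)}[Ye^{-Y}]+C\eta+o(1).
\end{equation}
Take $p=k=\ell$. Then $\E[Ye^{-Y}]$ is bounded below by Lemma~\ref{lem:clock}, and we get $\beta_j\ge-C\eta$. For general $p$ and $k$, \eqref{mean} gives $|\Gamma(p)|\le C\eta+|\beta_j|+o(1)$.

\smallskip
\emph{Step 3: the second moment of $Z$.}
Condition on the first $i$ rounds, on the event $\{r>i\}$, and let $\hat P_i$ be the half-perimeter of the hole. The map filling it has law $\P^{(\hat P_i,k)}$, and it is re-rooted uniformly before being explored. Hence the boundary edge $y$ at which the later pieces start is uniform and independent of $(r-i,z_{i+1},\dots,z_r)$. Since $z_i$ is a function of round $i$ and of $y$,
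\[
\E\big[\mathbf 1_{\{r>i\}}\,z_i\,(z_{i+1}+\dots+z_r)\,e^{-Y}\big]
=e^{-i\mu}\,\E\big[\mathbf 1_{\{r>i\}}\,z_i\,\Gamma(\hat P_i)\big].
\]
Expand $Z^2$, and use $|z_i|\le\mu$ and $\sum_{i\ge1}\mu e^{-i\mu}\le1$. For every $K'$,
\[
\E[Z^2e^{-Y}]\le\mu+2\sup_{x\in[\ell/K',K'\ell]}|\Gamma(x)|+2\,\P\big(P\text{ leaves the $K'$-window}\big).
\]
By Step 2 and Lemma~\ref{lem:clock}, $\E[Z^2e^{-Y}]\le C(\eta+|\beta_j|)+o(1)$.

\smallskip
By \eqref{test} and convexity, $(e^{-Y}-e^{-T_{j+1}})_+\le\eta|Z|e^{-Y}+C\eta^2$. The Cauchy--Schwarz inequality and \eqref{fact} complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
The sum of the $\beta_j$ over $|j|\le I$ telescopes, and is at most $1$. Since $\beta_j\ge-C\eta$ and $I\eta=\ln A\ge1$, we get
\[
\sum_{|j|\le I}(\eta+|\beta_j|)\le C\ln A.
\]
Summing the bound of Lemma~\ref{lem:step} and using the Cauchy--Schwarz inequality,
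\[
\E\big|e^{-T_{-I}}-e^{-T_I}\big|\le C\eta\sqrt{I\ln A}+o(1)=C\sqrt\eta\,\ln A+o(1).
\]

It remains to treat the two ends. By \eqref{kappa} and the pointwise bounds in the proof of Lemma~\ref{lem:mixed},
\[
T_I\le(1+A^{-1}+o(1))\,t\dd,\qquad T_{-I}\le(1+A^{-1}+o(1))\,t'N_\rho.
\]
We have $e^{-x}-e^{-(1+u)x}\le u$ for $x,u\ge0$. So \eqref{fact} bounds both $\E|e^{-t\dd}-e^{-T_I}|$ and $\E|e^{-t'N_\rho}-e^{-T_{-I}}|$ by $2/A+o(1)$. Altogether,
\[
\E\big|e^{-t\dd}-e^{-t'N_\rho}\big|\le\frac4A+C\sqrt\eta\,\ln A+o(1).
\]
Every subsequence has a further subsequence along which this holds, so it holds along the full sequence. Let $\eta\to0$ with $A$ fixed, and then $A\to\infty$. Since $t\dd$ and $t'N_\rho$ are tight, the result follows.
\end{proof}

\section{Application to the stable carpet}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Fix $i\ne j$. By Proposition~\ref{prop:input}, when $K$ and $L$ are large, with probability close to $1$ the half-degrees of $f_i$ and $f_j$ lie in the $K$-window and $E_n\le Ln$. So \eqref{transfer} carries Proposition~\ref{prop:compare} and Lemma~\ref{lem:clock} over to $\M_n$. We obtain
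\begin{equation}\label{onM}
t\,\dd(f_i,f_j)-t'N_{\rho_n}(f_i,f_j)\xrightarrow[n\to\infty]{(\P)}0,
\qquad\text{and $t\,\dd(f_i,f_j)$ is tight in }(0,\infty).
\end{equation}
Take $K_n=t'/t$.
\end{proof}

\begin{lemma}\label{lem:N}
Fix $\eps>0$. In the coupling of Proposition~\ref{prop:input}, almost surely $N_{\eps\sqrt\ell}(f_i,f_j)\to N_\eps(F_i,F_j)<\infty$.
\end{lemma}

\begin{proof}
The quantity $N_\eps(F_i,F_j)$ is finite because $\cS$ is connected and its faces are dense. Let $u\in(0,\eps)$. A chain of faces of $\cS$ with gaps at most $\eps-u$ gives, for large $n$, a chain of $\M_n$ with gaps at most $\eps\sqrt\ell$.

Conversely, take chains in $\M_n$ of bounded length with gaps at most $\eps\sqrt\ell$. Along a subsequence, each of their faces converges either to some $F_m$ or to a point. Replace each such point by a face of $\cS$ within distance $u/2$ of it. This gives a chain with gaps at most $\eps+u$.

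So all limit points of $N_{\eps\sqrt\ell}(f_i,f_j)$ lie between $N_{\eps+u}(F_i,F_j)$ and $N_{\eps-u}(F_i,F_j)$. On $\cS_\alpha$, the monotone function $x\mapsto N_x$ has countably many discontinuities. Almost surely $\eps J^{-1/(2\alpha)}$ is not one of them, since $J$ is independent and has a density. Let $u\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Pi_\ell=\Pi_{\ell,2}$ and $\theta=\theta_2$. For $\rho=o(\sqrt\ell)$, average the second estimate of \eqref{hom} over $p$ and $k$, using \eqref{tails}. For a constant $C_0>0$ and every fixed $x>0$, this gives
\begin{equation}\label{avg}
\Pi_{x\ell}(d\le\rho)\sim C_0\,x^{2-a}\,t'.
\end{equation}
By Lemma~\ref{lem:dual}, $C_0t\sim1/(C_\q\sigma_n)$ for some $C_\q>0$. Now \eqref{onM} and \eqref{avg} hold for \emph{every} sequence $\rho=o(\sqrt\ell)$. A diagonal argument therefore shows that for all $u>0$,
\begin{equation}\label{double}
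\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \P\left(\Big|\frac{\dd(f_i,f_j)}{C_\q\sigma_n}-\Pi_\ell(d\le\eps\sqrt\ell)\,N_{\eps\sqrt\ell}(f_i,f_j)\Big|>u\right)=0.
\end{equation}

For fixed $\eps$, the second term in the absolute value converges to $\theta(\eps)N_\eps(F_i,F_j)$, by Lemmas~\ref{lem:theta} and~\ref{lem:N}. The first term does not depend on $\eps$. Hence $\theta(\eps)N_\eps(F_i,F_j)$ is Cauchy in probability as $\eps\to0$. Call its limit $D^\dagger(F_i,F_j)$.

By \eqref{double}, $\dd(f_i,f_j)/(C_\q\sigma_n)$ converges in probability to $D^\dagger(F_i,F_j)$ in the coupling of Proposition~\ref{prop:input}. This proves the joint convergence. Symmetry and the triangle inequality pass to the limit, and $D^\dagger(F_i,F_j)>0$ for $i\ne j$ by \eqref{onM}. So $D^\dagger$ is a distance, and in particular $\theta>0$.

We know from Lemma~\ref{lem:theta} that $\theta(\eps)\to0$. The same diagonal argument applied to \eqref{avg} gives $\theta(\eps/\sqrt x)/\theta(\eps)\to x^{2-a}$ as $\eps\to0$. Thus $\theta$ is regularly varying with index $2(a-2)=2\alpha-3$.

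Finally, let $\theta$ and $\tilde\theta$ come from two weight sequences with the same $\alpha$. Both $\theta(\eps)N_\eps(F_1,F_2)$ and $\tilde\theta(\eps)N_\eps(F_1,F_2)$ converge to positive limits, so $\tilde\theta/\theta$ converges to a positive constant. After changing $C_\q$, the same $\theta$ and the same $D^\dagger$ therefore serve for every $\q$.
\end{proof}

\end{document}
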